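# Near-optimal multiplication in finite fields comes from curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu_q(n)$ be the tensor rank of multiplication in $\mathbb F_{q^n}$ over $\mathbb F_q$. Equivalently, it is the tensor rank of the one-dimensional $n\times n$ Delsarte–Gabidulin code. We prove a converse to the Chudnovsky–Chudnovsky construction. If $n\ge 80(g+1)$, every decomposition of length $2n-1+g$ is an evaluation algorithm on a curve of some genus $g_0\le g$, apart from $O(g-g_0)$ of its products. It follows that
$$\lim_{n\to\infty}\frac{\mu_q(n)}{n}=2+\frac{2}{\sqrt q-2}$$
for every square $q\ge163^2$. For all sufficiently large $q$ we obtain $\liminf \mu_q(n)/n=2+2/(A(q)-1)$, where $A(q)$ is Ihara's constant. We also determine new infinite families of exact values of $\mu_q(n)$.

## 1. Introduction

A *multiplication algorithm of length $R$* for $\mathbb F_{q^n}/\mathbb F_q$ is an identity
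$$xy=\sum_{i=1}^R\varphi_i(x)\psi_i(y)\,w_i\qquad(x,y\in\mathbb F_{q^n}),\tag{1}$$
where the $\varphi_i,\psi_i$ are $\mathbb F_q$-linear forms and $w_i\in\mathbb F_{q^n}$. The least possible $R$ is $\mu_q(n)$. Requiring $\varphi_i=\psi_i$ defines $\mu_q^{\rm sym}(n)\ge\mu_q(n)$.

Byrne, Neri, Ravagnani and Sheekey [BNRS] proposed tensor rank as a basic parameter of rank-metric codes. The one-dimensional $n\times n$ Delsarte–Gabidulin code has tensor rank $\mu_q(n)$, and Kruskal's bound gives $\mu_q(n)\ge 2n-1$. They note that determining this rank is open when $n$ is large compared with $q$. It is also a classical problem of algebraic complexity, surveyed in [B+]. The excess over Kruskal's bound is called the tensor rank defect in [BBC].

### Previous results

Curves are smooth, projective and geometrically irreducible. Let $N_q(g)$ be the largest number of rational points on a curve of genus $g$ over $\mathbb F_q$. Put
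$$A(q)=\limsup_{g\to\infty}\frac{N_q(g)}g,\qquad m_q=\liminf_{n\to\infty}\frac{\mu_q(n)}n,\qquad M_q=\limsup_{n\to\infty}\frac{\mu_q(n)}n .$$
One has $A(q)\le\sqrt q-1$ [DV], with equality for square $q$ [Ih]. Also $A(q)\ge c\log q$ for an absolute constant $c>0$ [Se].

*Exact values.* Winograd [W] and de Groote [dG] showed that $\mu_q(n)=2n-1$ exactly when $n\le q/2+1$, and that all algorithms of this length interpolate on the projective line. Shokrollahi [Sh] used elliptic curves to obtain $\mu_q(n)=2n$ for roughly the next $\sqrt q$ values of $n$.

*Upper bounds.* Chudnovsky and Chudnovsky [CC] introduced interpolation on arbitrary curves. Building on Shparlinski, Tsfasman and Vlăduţ [STV], Randriambololona [R1, §§5–6] proved the following.

* **(U1)** If $A(q)>5$, then $m_q\le 2+2/(A(q)-1)$. If $q\ge49$ is a square, then $M_q\le2+2/(\sqrt q-2)$. Both bounds also hold for $\mu_q^{\rm sym}$.
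* **(U2)** Let $q>5$. If a curve of genus $g<2n-1$ has a closed point of degree $n$ and at least $2n-1+g$ rational points, then $\mu_q(n)\le2n-1+g$.

*Lower bounds.* The known asymptotic lower bounds come from Hamming-metric codes. They are $m_2\ge3.52$ [BD] and
$$m_q\ge 2+\frac2{q-1}\qquad(q>2);\tag{2}$$
see [STV] and [B+, §4.1]. So even for square $q$, the order of magnitude of $m_q-2$ was only known to lie between $1/q$ and $1/\sqrt q$. To my knowledge, $m_q$ was not known for any $q$.

### New results

**Theorem A.** *For every prime power $q$,*
$$m_q\ \ge\ 2+\frac{2}{\max\{A(q)-1,\,160\}}.$$
*If $A(q)\ge161$, which holds for all sufficiently large $q$, then*
$$m_q=2+\frac2{A(q)-1}.$$
*If $q\ge163^2$ is a square, then*
$$\lim_{n\to\infty}\frac{\mu_q(n)}n=\lim_{n\to\infty}\frac{\mu^{\rm sym}_q(n)}n=2+\frac2{\sqrt q-2}.$$

The lower bound improves (2) for every $q\ge163$. For large $q$, the Chudnovsky method is therefore asymptotically optimal among all bilinear algorithms, and determining $m_q$ is equivalent to determining $A(q)$.

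**Theorem B.** *Let $q\ge81^2$ and $n\ge q/2+1$, and put*
$$g_*=\left\lceil\frac{2n-q-2}{\lfloor2\sqrt q\rfloor-1}\right\rceil .$$
*Then $\mu_q(n)\ge2n-1+g_*$. Equality holds if $N_q(g_*)\ge2n-1+g_*$, and in particular if there is a maximal curve of genus $g_*$ over $\mathbb F_q$.*

For example, the Hermitian curve over $\mathbb F_{2^{16}}$ has genus $32640$, and it gives $\mu_{2^{16}}(8372289)=2^{24}+1$.

Both theorems follow from a structure theorem.

**Theorem C.** *Consider an algorithm (1) of length $R=2n-1+g$, with $n\ge80(g+1)$. There is a curve $C/\mathbb F_q$ of genus $g_0\le g$, having a closed point $Q$ with residue field $\mathbb F_{q^n}$, such that the following hold with $e=g-g_0$.*

*(a) $\#C(\mathbb F_q)\ge R-13e$.*

*(b) There are divisors $D,D'$ of degree at most $n-1+g_0+3e$, and linear maps $\Lambda:\mathbb F_{q^n}\to L(D)$ and $\Lambda':\mathbb F_{q^n}\to L(D')$, with $(\Lambda x)(Q)=(\Lambda'x)(Q)=x$. For at least $R-41e$ indices $i$,*
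$$\varphi_i(x)=\alpha_i\,(\Lambda x)(P_i),\qquad\psi_i(y)=\beta_i\,(\Lambda'y)(P_i),$$
*where $\alpha_i,\beta_i\in\mathbb F_q^*$ and the $P_i\in C(\mathbb F_q)$ are distinct. The supports of $D,D'$ avoid $Q$ and the $P_i$.*

The constants have not been optimized. The results do not determine $m_q$ for small $q$, such as $q=2$.

### Related work and method

Randriambololona [R2] showed that every symmetric algorithm is an evaluation algorithm on a scheme, its quadratic hull. This scheme may be zero-dimensional or reducible. He also remarked that an algorithm of length at most $3n-4$ that is realized on an *integral* variety comes from a curve.

The Freiman-type theorems of [BCZ, CZ] likewise begin inside a function field. Inverse theorems that begin with finite data include [BSZ], for defect zero in prime-degree extensions, and the recent [LY], for defect one in MDS codes. Here a curve must be constructed from finite data when the defect is a constant fraction of $n$.

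The main new tool is Lemma 2. It says that either two general elements generate the growth of a product of subspaces, or passing to smaller subspaces decreases the defect. An extremal argument, in the spirit of Hamidoune's isoperimetric method, then produces exactly linear growth (§5). Linear growth gives commuting operators, as in the flat extension theorems of Curto and Fialkow, and their spectrum is the curve (§6). We then lift the algorithm to the curve (§§7–9) and descend to $\mathbb F_q$ (§10).

We use standard function field theory, including Riemann–Roch and Clifford's theorem [St], and two further results.

* **Linear Kneser theorem** [HLX]. Let $A,B$ be nonzero subspaces of a finite separable field extension, and let $H=\{z:zAB\subseteq AB\}$. Then $H$ is a field and $\dim AB\ge\dim A+\dim B-\dim H$.
* **Equations of curves** [Mu, SD]. On a curve of genus $g_0$, a divisor $D$ of degree at least $2g_0+1$ is very ample, and $\bigoplus_iL(iD)$ is generated in degree one. If $\deg D\ge2g_0+2$, its ideal of relations is generated by quadrics.

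## 2. Theorem C implies Theorems A and B

*Proof of Theorem A.* Write $m_q=2+\eta$. For the lower bound we may assume $\eta<1/80$. Take optimal algorithms along a sequence of $n$ with $\mu_q(n)/n\to m_q$. Then $g/n\to\eta$, so Theorem C applies for large $n$.

Fix $A'>\max\{A(q),13\}$. There is a constant $c$ with $N_q(h)\le A'h+c$ for all $h$. Hence
$$R\le N_q(g_0)+13(g-g_0)\le A'g+c .$$
Dividing by $n$ gives $2+\eta\le A'\eta$. Therefore $\eta\ge2/\max\{A(q)-1,12\}$, which implies the stated lower bound. The equalities follow from (U1). ∎

*Proof of Theorem B.* Put $\tau=\lfloor2\sqrt q\rfloor\ge162$ and write $\mu_q(n)=2n-1+g$. If $n<80(g+1)$, then
$$g>\frac{2n-160}{160}\ge\frac{2n-q-2}{\tau-1}.$$
Otherwise Theorem C and the Weil–Serre bound give
$$2n-1+g\le q+1+\tau g_0+13(g-g_0)\le q+1+\tau g .$$
In both cases $g\ge g_*$.

The equality statement follows from (U2). A closed point of degree $n$ exists because $2g_*+1\le q^{(n-1)/2}(\sqrt q-1)$ [St, Cor. 5.2.10]. A maximal curve of genus $g_*$ has $q+1+\tau g_*\ge2n-1+g_*$ rational points. ∎

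## 3. Setup

Fix an algorithm as in Theorem C. Put $u=g+1$, so that $n\ge80u$.

We work over an infinite field until §10. Choose a prime $\ell\nmid n$ and put
$$k=\bigcup_i\mathbb F_{q^{\ell^i}},\qquad K=\mathbb F_{q^n}\otimes_{\mathbb F_q}k .$$
Then $K$ is a field of degree $n$ over $k$, which we view inside $\bar k$. Identity (1) extends $k$-bilinearly to $K$.

Subspaces and dimensions are over $k$ unless otherwise indicated. The product $AB$ of two subspaces is the span of the products of their elements. For nonzero $A,B$, put
$$\gamma(A,B)=\dim AB-\dim A-\dim B+1 .$$

For $S,T\subseteq\{1,\dots,R\}$, define
$$U_S=\bigcap_{i\in S}\ker\varphi_i,\qquad V_T=\bigcap_{i\in T}\ker\psi_i .$$
Call $S$ *$\varphi$-independent*, or a *$\varphi$-basis*, if the family $(\varphi_i)_{i\in S}$ is independent, or a basis of the dual of $K$. Let $\nu_\varphi(S)$ be $|S|$ minus the rank of this family. Use the same terms for $\psi$.

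**Lemma 1.** *(a) If $S,T$ are disjoint and $U_S,V_T\ne0$, then $\gamma(U_S,V_T)\le g-\nu_\varphi(S)-\nu_\psi(T)$.*

*(b) If $U_S\ne0$, the complement of $S$ contains a $\psi$-basis. The same holds with $\varphi$ and $\psi$ exchanged.*

*Proof.* By (1), $U_SV_T$ lies in the span of the $w_i$ with $i\notin S\cup T$. Together with $\dim U_S=n-|S|+\nu_\varphi(S)$ and its analogue for $V_T$, this gives (a). If $T$ is the complement of $S$, then $U_SV_T=0$. Since $K$ is a field, this gives (b). ∎

Fix a $\varphi$-independent set $S_0$ such that $X_0=U_{S_0}$ has dimension $9u$. Fix a $\psi$-basis $I_0$ disjoint from $S_0$, and let $(v_i)_{i\in I_0}$ be the dual basis of $K$. Put
$$d=9u-1+g=10u-2\le n/8 .$$
Since $\langle v_i:i\in J\rangle=V_{I_0\setminus J}$, Lemma 1 gives
$$\dim\big(X_0\,\langle v_i:i\in J\rangle\big)\le d+|J|\qquad(J\subseteq I_0).\tag{3}$$

## 4. The key lemma

**Lemma 2.** *Let $X,V\subseteq K$ be nonzero subspaces with $\dim X\ge2$. For every $(a,b)$ in some nonempty Zariski open subset of $X\times X$, one of the following holds.*

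*(i) $X^2V=aXV+bXV$.*

*(ii) There are subspaces $X'\subset X$ and $V'\subset V$, of codimensions $r\ge1$ and $s\ge1$, such that $a,b\in X'$ and*
$$\dim XV'\le\dim XV-r,\qquad\dim X'V'\le\dim XV-r-2s .$$

*Proof.* Let $\xi_1,\dots,\xi_j$ be a basis of $X$. Extend scalars to $k'=k(t_1,\dots,t_{2j})$, keeping the names $X,V$. Put $a=\sum t_i\xi_i$ and $b=\sum t_{j+i}\xi_i$. If (i) holds over $k'$, it holds for general specializations of the $t_i$.

Otherwise, choose a nonzero $k'$-linear form $\lambda$ on $X^2V$ that vanishes on $aXV+bXV$. Put
$$X'=\{x\in X:\lambda(xXV)=0\},\qquad V'=\{v\in V:\lambda(X^2v)=0\}.$$
Their codimensions $r,s$ are positive, and $a,b\in X'$. The forms $z\mapsto\lambda(xz)$ on $XV$, for $x\in X$, make up a space of dimension $r$. They vanish on $XV'$ and on $X'V$. So each of these two spaces has dimension at most $\dim XV-r$.

Let $\partial$ be one of the derivations $\partial/\partial t_i$. It acts coefficientwise on $K\otimes k'$ and on linear forms. It preserves $X$ and $V$, because they are defined over $k$. For $x\in X'$, $y\in X$ and $v\in V$, differentiate the identity $\lambda(xyv)=0$. The terms containing $\partial y$ or $\partial v$ vanish because $x\in X'$. What remains is
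$$(\partial\lambda)(xyv)=-\lambda\big((\partial x)\,yv\big).\tag{4}$$
In particular, the form $z\mapsto(\partial\lambda)(yz)$ vanishes on $X'V'$.

Suppose that $v,v'\in V$ and $av+bv'\in X'V'$. Applying this form and (4) gives
$$\lambda\big((\partial a)yv+(\partial b)yv'\big)=0\qquad(y\in X).$$
As $\partial$ runs over the $2j$ derivations, we get $\lambda(\xi_iyv)=\lambda(\xi_iyv')=0$ for all $i$ and $y$. Thus $v,v'\in V'$. The map $(v,v')\mapsto av+bv'$ therefore induces an injection
$$(V/V')\oplus(V/V')\hookrightarrow X'V/X'V'.$$
This proves (ii) over $k'$.

Finally, choose bases of $X'$ and $V'$ with polynomial coordinates, the first containing $a,b$. Under a general specialization they remain independent, and the dimensions of $XV'$ and $X'V'$ do not increase. So (ii) holds for general $(a,b)$ over $k$. ∎

## 5. Exactly linear growth

We first rule out obstructions coming from other fields. In the next lemma, $H$ need not be contained in $K$.

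**Lemma 3.** *Let $0\ne X\subseteq X_0$, and let $H\subset\bar k$ be an extension of $k$ of finite degree $h$.*

*(a) $\dim X\le(1+dh/n)\dim_H HX$.*

*(b) If $2\le h\le\sigma$ and $\dim HX\le\sigma+h$, then $\dim X\le\frac58(\sigma+2)$.*

*Proof.* (a) Choose a nonzero $H$-subspace $N\subseteq HX$ maximizing
$$\rho=\frac{\dim(X\cap N)}{\dim_HN}.$$
Then $\dim X\le\rho\dim_HHX$. By maximality, for each $H$-subspace $N'\subseteq N$, the image of $X\cap N$ in $N/N'$ has dimension at least $\rho\dim_H(N/N')$.

We have $\sum_{i\in I_0}v_iN=HK$, and $\kappa=\dim_HHK\ge n/h$. Add the spaces $v_iN$ one at a time, and keep an index only when the sum grows. Let $J$ be the set of indices kept, so $|J|\le\kappa$.

Suppose that adding $v_iN$ to the current sum $\Sigma$ raises its $H$-dimension by $c$. Taking $N'=N\cap v_i^{-1}\Sigma$ shows that the corresponding sum of the spaces $v_j(X\cap N)$ gains at least $\rho c$ in $k$-dimension. By (3),
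$$\rho\kappa\le d+|J|\le d+\kappa .$$
Hence $\rho\le1+dh/n$.

(b) By (a) and $d\le n/8$, we have $\dim X\le(\sigma+h)(1/h+1/8)$. This expression is convex in $h$. Its value at $h=2$ is $\frac58(\sigma+2)$. Its value at $h=\sigma$ is $2+\sigma/4$, which is no larger. ∎

Call $X\subseteq K$ *primitive* if it contains $a\ne0$ and $b$ with $k(b/a)=K$. A general pair in $X\times X$ then has this property, since it amounts to the independence of $a^{n-1},a^{n-2}b,\dots,b^{n-1}$.

The space $X_0$ is primitive. Indeed, fix $0\ne a\in X_0$. If $X_0\subseteq Ha$ for an intermediate field $H\ne K$, Lemma 3(a) gives $9u\le1+d/2=5u$, which is false. There are finitely many intermediate fields and $k$ is infinite, so some element of $a^{-1}X_0$ generates $K$.

**Lemma 4.** *If $X\subseteq X_0$ is primitive, $V\neq0$ and $XV\ne K$, then $\gamma(X,V)\ge0$.*

*Proof.* Suppose not, so that $\sigma=\dim XV-\dim V\le\dim X-2$. Let $H$ be the stabilizer of $XV$, of degree $h$. Then $H\ne K$. Kneser's theorem, applied to $HX$ and $V$, gives $\dim HX\le\sigma+h$. This forces $h\ge2$.

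Primitivity gives $\dim HX\ge2h$, so $h\le\sigma$. Lemma 3(b) now gives $\dim X\le\frac58\dim X$, a contradiction. ∎

**Proposition 5.** *There are $X\subseteq X_0$, a nonzero proper subspace $V\subset K$, and $a,b\in X$ with $k(b/a)=K$, with the following properties. Put $\gamma_0=\gamma(X,V)$ and $\sigma=\dim X-1+\gamma_0$. Then*
$$0\le\gamma_0\le g,\qquad\operatorname{codim}_{X_0}X\le2(g-\gamma_0),$$
$$X^2V=aXV+bXV,\qquad\dim X^iV=\dim V+i\sigma\quad(0\le i\le3).$$

*Proof.* Call $(X,V)$ *admissible* if it satisfies the hypotheses of Lemma 4 and, with $\gamma=\gamma(X,V)$,
$$\operatorname{codim}_{X_0}X\le2(g-\gamma),\qquad\dim V\ge d+\gamma,\qquad n-\dim XV\ge d+\gamma .$$
Then $0\le\gamma\le g$. By (3), the pair $(X_0,\langle v_i:i\in J\rangle)$ is admissible when $|J|=d+g$. Choose an admissible pair with least $\gamma$, and call this value $\gamma_0$. Note that $\sigma=\dim XV-\dim V\le d$.

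*Step 1: we may assume $\dim V\le(n-\sigma)/2$.* Let $W=(XV)^\perp$ for the trace form of $K/k$. Then $XW\subseteq V^\perp$. It follows that $\gamma(X,W)\le\gamma_0$ and that $(X,W)$ is admissible. So it too is a minimizer. Since $\dim V+\dim W=n-\sigma$, we may replace $V$ by $W$ if necessary.

*Step 2: alternative (i) of Lemma 2 holds.* Choose $(a,b)$ as in Lemma 2 with $k(b/a)=K$, and suppose (ii) holds. Then $X'$ is primitive. From $aV'\subseteq X'V'$ we get $r+s\le\sigma$. Thus $s<d\le\dim V$, and $V'\ne0$.

* If $r\ge2s$, use the pair $(X,V')$. It has $\gamma(X,V')\le\gamma_0-r+s\le\gamma_0-s$.
* If $r<2s$, use the pair $(X',V')$. It has $\gamma(X',V')\le\gamma_0-s$.

In both cases $\gamma$ falls by at least $s$. The first space loses at most $2s$ dimensions, the second loses $s$, and their product shrinks. So the new pair is admissible, contradicting minimality.

*Step 3: the growth is linear.* Put $\sigma_i=\dim X^{i+1}V-\dim X^iV$. By Step 2, for $i\ge1$ multiplication by $b$ gives a surjection
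$$X^iV/aX^{i-1}V\longrightarrow X^{i+1}V/aX^iV .$$
Hence $\sigma_2\le\sigma_1\le\sigma$. By Step 1,
$$n-\dim X^3V\ge(n-5d)/2\ge d+g .$$
So $(X,XV)$ and $(X,X^2V)$ are admissible, with defect at most $\gamma_0$. Minimality gives $\sigma_1=\sigma_2=\sigma$. ∎

Fix the data of Proposition 5. Note that $\dim X\ge9u-2g>7u$.

## 6. Construction of the curve

**Proposition 6.** *There is a function field $F/k$ in one variable, with full constant field $k$ and genus $g_0\le\gamma_0$, and a place $Q$ with residue field $K$. Moreover, there is a divisor $D_\infty$ of degree at most $\sigma$, with support avoiding $Q$, such that evaluation at $Q$ maps a subspace of $L(D_\infty)$ isomorphically onto $a^{-1}X$.*

*Proof.* Put $Y=a^{-1}X$, $f=b/a$ and $W_i=Y^iV$. Then $1,f\in Y$, and $W_{i+1}=W_i+fW_i$ for $i\ge1$.

*Step 1: commuting operators.* Consider the $k[t]$-module
$$M=W_1[t]\big/(t-f)W_0[t].$$
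Substituting $t=f$ gives a map $\varepsilon:M\to K$. Let $M_i$ be the image in $M$ of the polynomials of degree less than $i$. For $i\ge1$ we have $\varepsilon(M_i)=W_i$ and
$$\dim M_i\le i\dim W_1-(i-1)\dim W_0=\dim V+i\sigma .$$
By Proposition 5, $\varepsilon:M_i\to W_i$ is therefore bijective for $i=1,2,3$.

For $x\in Y$, define a $k[t]$-linear map $W_1[t]\to M$ by sending $y\in W_1$ to the unique element of $M_2$ with $\varepsilon$-image $xy$. For $v\in W_0$, it sends $(t-f)v$ into $M_3\cap\ker\varepsilon=0$. So it induces $\theta_x\in\operatorname{End}_{k[t]}(M)$. The map $x\mapsto\theta_x$ is linear, and
$$\theta_1=1,\qquad\theta_f=t,\qquad\varepsilon\theta_x=x\varepsilon,\qquad\theta_xM_i\subseteq M_{i+1}.$$
Any commutator $[\theta_x,\theta_y]$ sends $M_1$ into $M_3\cap\ker\varepsilon=0$. Since $M_1$ generates $M$, the $\theta_x$ commute.

*Step 2: the function field.* The module $M$ is the cokernel of an injective matrix with $\dim V$ columns and entries of degree at most one. So $M$ has rank $\sigma$. The dimension of its torsion submodule is the degree of the gcd of the maximal minors, which is at most $\dim V<n$.

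Since $k[f]=K$, the $k[t]$-module $K$ is simple. Hence $\varepsilon$ is surjective and kills the torsion. Let $\bar M$ be $M$ modulo torsion, and let $\mathcal O\subseteq\operatorname{End}_{k[t]}(\bar M)$ be the algebra generated by the $\theta_x$. It is commutative, and finite and free over $k[t]$. The identity $\varepsilon\theta_x=x\varepsilon$ gives a surjective homomorphism $\mathcal O\to K$ with $\theta_x\mapsto x$.

Choose a minimal prime $\mathfrak p$ of $\mathcal O$ inside the kernel. Its elements are zero divisors, so $\mathfrak p\cap k[t]=0$. Let $F$ be the fraction field of $\mathcal O/\mathfrak p$. It is a residue field of the Artinian algebra $\mathcal O\otimes k(t)$, which acts faithfully on a space of dimension $\sigma$ over $k(t)$. Hence $[F:k(t)]\le\sigma$.

Let $\tilde x\in F$ be the image of $\theta_x$, and put $\tilde Y=\{\tilde x:x\in Y\}$. Each $\tilde x$ is integral over $k[t]$. The operator $\theta_x/t$ preserves the $k[1/t]$-lattice generated by $M_1$ in $M\otimes k(t)$, so $\tilde x/t$ is integral over $k[1/t]$. Therefore
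$$\tilde Y\subseteq L(D_\infty),$$
where $D_\infty$ is the pole divisor of $t$.

By lying over, $F$ has a place $Q$, not a pole of $t$, whose residue field $K'$ contains $K$ and for which $\tilde x(Q)=x$. In particular $\dim\tilde Y=\dim X$. Embed $K'$ in $\bar k$ over $K$.

*Step 3: the constant field.* Let $H$ be the full constant field of $F$, of degree $h$ over $k$. Then $h\le\sigma$ and
$$\dim_kL(D_\infty)\le[F:k(t)]+h\le\sigma+h .$$
Evaluating at $Q$ gives $\dim HX\le\sigma+h$. If $h\ge2$, Lemma 3(b) gives $3\dim X\le5(\gamma_0+1)\le5u$, which is false. So $H=k$.

*Step 4: the genus.* We have $\deg D_\infty\le\dim X-1+\gamma_0<2\dim X-2$. By Clifford's theorem, $D_\infty$ is nonspecial. Thus $\dim X\le\sigma+1-g_0$, that is, $g_0\le\gamma_0$.

*Step 5: the residue field.* If $z$ and $tz$ both lie in $L(D_\infty)$, then $z$ is constant. Hence $\dim(\tilde Y+t\tilde Y)\ge2\dim X-1$. So $\tilde Y+t\tilde Y$ has codimension at most $2\gamma_0<\dim X$ in $L(2D_\infty)$.

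For $0\ne z\in L(D_\infty)$, the space $z\tilde Y$ therefore meets it nontrivially. Write $z\tilde x=\tilde y_1+t\tilde y_2$ with $x\ne0$. Evaluating at $Q$ shows that $z(Q)\in K$.

Finally, $\deg D_\infty\ge\dim X-1\ge2g_0+1$, so $D_\infty$ is very ample. The values $z(Q)$ therefore generate $K'$, and $K'=K$. ∎

From now on, $e=g-g_0$.

## 7. Lifting subspaces to the curve

For a nonzero finite-dimensional subspace $E\subset F$, let $D(E)$ be the least divisor with $E\subseteq L(D(E))$. Put $\deg E=\deg D(E)$. This degree is unchanged when $E$ is multiplied by a nonzero function. The degree of a single function means the degree of its pole divisor. We use three standard facts.

* **(F1)** If $E\cap E'\ne0$, then $\deg(E+E')+\deg(E\cap E')\le\deg E+\deg E'$. Indeed, $D(E+E')$ is the maximum of $D(E)$ and $D(E')$, and $D(E\cap E')$ is at most their minimum.
* **(F2)** We have $\deg E\ge\dim E-1$. If $\dim E>g_0$, then $D(E)$ is nonspecial, so $\deg E\ge\dim E-1+g_0$.
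* **(F3)** If $\deg D<n$ and the support of $D$ avoids $Q$, then evaluation at $Q$ is injective on $L(D)$.

A *lift* of a nonzero subspace $A\subseteq K$ is a subspace $\tilde A$ of the local ring $\mathcal O_Q$ that evaluation maps isomorphically onto $A$. We write $x\mapsto\tilde x$ for the inverse map. The support of $D(\tilde A)$ avoids $Q$.

Let $\delta(A)$ be the least degree of a lift, and define the *excess*
$$\operatorname{ex}(A)=\delta(A)+1-\dim A .$$
Both are unchanged when $A$ is multiplied by an element of $K^*$. Proposition 6 says that $\operatorname{ex}(X)\le\gamma_0$.

Call a lift *small* if its degree is less than $n/2$. Two small lifts of the same space are proportional. Indeed, (F3) gives $\tilde x\tilde y'=\tilde x'\tilde y$ for all $x,y\in A$. In particular, a small lift has degree $\delta(A)$.

The next lemma transfers a degree bound from one space to another.

**Lemma 7.** *Let $A,B\subseteq K$ be nonzero, and put $\Delta=\dim A-1+\gamma(A,B)+\operatorname{ex}(B)$. Suppose that*
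$$\dim A+\gamma(A,B)\le\dim B,\qquad2\delta(B)<n,\qquad3\Delta<n .$$
*Then $\operatorname{ex}(A)\le\gamma(A,B)+\operatorname{ex}(B)$.*

*Proof.* We may assume $1\in A$. Fix a small lift $\tilde B$. For $0\ne z\in A$, put $B_z=\{y\in B:zy\in B\}$. Since $B+zB\subseteq AB$,
$$\dim B_z\ge\dim B-\dim A-\gamma(A,B)+1\ge1 .$$
By (F3), the function $f_z=\widetilde{zy}/\tilde y$ does not depend on the choice of $0\ne y\in B_z$. It satisfies $f_z(Q)=z$.

The lift of $B_z$ lies in $L(D(\tilde B)-(f_z)_\infty)$. So $\dim B_z\le\delta(B)-\deg f_z+1$, which gives $\deg f_z\le\Delta$.

Put $f_0=0$. For $c\in k$, the function $f_{z+cz'}-f_z-cf_{z'}$ has degree at most $3\Delta<n$ and vanishes at $Q$, so it is zero. Thus the $f_z$ form a lift $\tilde A$ containing $1$. A general element of $\tilde A$ has pole divisor $D(\tilde A)$. Hence $\deg\tilde A\le\Delta$. ∎

The following version of Castelnuovo's hyperplane section argument keeps the losses in Lemma 7 from accumulating.

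**Lemma 8.** *Suppose that $\delta(A)+\delta(B)<n$, $\operatorname{ex}(A)\le\dim B-2$ and $\operatorname{ex}(B)\le\dim A-2$. Then $\operatorname{ex}(A)$ and $\operatorname{ex}(B)$ are both at most $\gamma(A,B)$.*

*Proof.* By symmetry it suffices to treat $A$. Take lifts $\tilde A,\tilde B$ of least degree. By (F3), $\dim\tilde A\tilde B=\dim AB$. Divide $\tilde A$ by one of its nonzero elements, so that $1\in\tilde A$. Choose $z\in\tilde A$ with pole divisor $D(\tilde A)$. Then $[F:k(z)]=\delta(A)$.

For a subspace $E\subset F$, let $\operatorname{rk}E$ be the dimension over $k(z)$ of its $k(z)$-span. This equals $\dim E$ minus the $k[t]$-rank of the kernel of the map $E[t]\to F$ given by $t\mapsto z$.

An element of that kernel has the form $(t-z)p(t)$ with $p\in F[t]$. By Gauss's lemma at each place, the coefficients of $p$ lie in $L(D(E)-D(\tilde A))$. Therefore
$$\operatorname{rk}\tilde A\ge\dim A-1,\qquad\operatorname{rk}\tilde B\ge\dim B-\max\{0,\ \delta(B)-\delta(A)+1\}.$$
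The hypotheses on the excesses now give $\operatorname{rk}\tilde A+\operatorname{rk}\tilde B>\delta(A)$.

It follows that $\tilde A\tilde B$ spans $F$ over $k(z)$. Otherwise a nonzero $k(z)$-linear form $\lambda$ would kill it. The spans of $\tilde A$ and $\tilde B$ would then be orthogonal for the nondegenerate pairing $\lambda(xy)$, which their dimensions forbid.

The kernel of $(\tilde A\tilde B)[t]\to F$ contains $(t-z)\tilde B[t]$. Hence
$$\delta(A)=\operatorname{rk}(\tilde A\tilde B)\le\dim AB-\dim B ,$$
which is the claim. ∎

## 8. Lifting the whole algorithm

Put $m=\lfloor n/2\rfloor-2u$. A space of dimension at most $m$ and excess at most $g$ has a small lift.

**Proposition 9.** *(a) If $3u\le\dim U_S\le m$, then $g_0\le\operatorname{ex}(U_S)\le g$.*

*(b) If $\dim U_S\ge3u$, then $\nu_\varphi(S)\le e$.*

*The same statements hold for $V_T$ and $\nu_\psi(T)$.*

*Proof.* (a) The lower bound is (F2). For the upper bound we may assume that $S$ is independent.

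Call $(S,T)$ a *window* if $S$ is $\varphi$-independent, $T$ is $\psi$-independent, $S\cap T=\varnothing$, and both $\dim U_S$ and $\dim V_T$ lie in $[3u,m]$. Call a window *good* if $U_S$ and $V_T$ both have excess at most $g$. By Lemma 1(b), every independent $S$ or $T$ of an allowed size belongs to a window. So it suffices to show that all windows are good.

*One window is good.* Put $c=\operatorname{codim}_{X_0}X\le2(g-\gamma_0)$. Choose $T\subset I_0$ with $\dim V_T=4u$. Then $\gamma(V_T,X)\le g+c$, and $4u+g+c\le9u-c=\dim X$. Lemma 7 gives
$$\operatorname{ex}(V_T)\le g+c+\gamma_0\le3g .$$
Choose an independent $S$ disjoint from $T$ with $\dim U_S=3u$. Lemma 7, applied to $(U_S,V_T)$, gives $\operatorname{ex}(U_S)\le4g$. In both applications $\delta(B)<10u$ and $\Delta<7u$, so the size conditions hold. Lemmas 8 and 1 now show that $(S,T)$ is good.

*Goodness passes to adjacent windows.* Call two windows adjacent if they differ by adding or deleting one index. By symmetry, suppose that $(S,T)$ is good and $(S',T)$ is adjacent to it.

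If $S'\supset S$, restricting a lift gives $\operatorname{ex}(U_{S'})\le g+1$.

If $S'=S\setminus\{i\}$, extend $S$ to a $\varphi$-basis $I$ disjoint from $T$. Let $(x_l)_{l\in I}$ be the dual basis, and choose $j\in I\setminus S$. The plane $\langle x_i,x_j\rangle$ equals $U_{I\setminus\{i,j\}}$. By Lemma 1 and Lemma 7 with $B=V_T$, it has a lift of degree at most $2g+1$. Rescale that lift to agree at $x_j$ with a small lift of $U_S$. The sum of the two is a lift of $U_{S'}$, and (F1) gives $\operatorname{ex}(U_{S'})\le3g$.

In either case $\operatorname{ex}(U_{S'})\le3g+1=3u-2$, and
$$\delta(U_{S'})+\delta(V_T)\le2m+4g-1<n .$$
Lemmas 8 and 1 show that $(S',T)$ is good.

*The graph of windows is connected.* The independent subsets of a spanning family, with sizes in $[n-m,n-3u]$, are connected under adding and deleting elements. This follows from the exchange property. By Lemma 1(b), the windows with a fixed $S$ are therefore connected. If $S\subset S'$ are allowed sets differing by one index, any $T$ forming a window with $S'$ also forms one with $S$. Hence all windows are connected, and all are good.

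(b) Enlarging $S$ does not decrease $\nu_\varphi(S)$, so assume $\dim U_S=3u$. Choose an independent $T$ disjoint from $S$ with $\dim V_T=3u$. By (a), Lemma 8 and Lemma 1,
$$g_0\le\operatorname{ex}(U_S)\le\gamma(U_S,V_T)\le g-\nu_\varphi(S).$$
∎

**Proposition 10.** *There is a linear map $\Lambda:K\to\mathcal O_Q$, with $(\Lambda x)(Q)=x$, such that $\Lambda U_S$ is a small lift whenever $1\le\dim U_S\le m$. If $\dim U_S\ge3u$, then*
$$c(S):=\deg\Lambda U_S+1-g_0-\dim U_S$$
*satisfies $0\le c(S)\le3e$. There is a corresponding map $\Lambda'$ for the spaces $V_T$.*

*Proof.* Every nonzero $U_S$ of dimension at most $m$ lies in one of dimension $m$. By Proposition 9 it has a small lift.

Fix a $\varphi$-basis $I$, its dual basis $(x_i)$, and $i_0\in I$. Choose any lift $\Lambda x_{i_0}$. Define $\Lambda x_i$ by requiring that $\Lambda$ be small on the plane $\langle x_{i_0},x_i\rangle$, and extend linearly. These requirements determine $\Lambda$ up to a common factor.

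Let $i_0\in J\subseteq I$ with $|J|\le m$. A small lift of $\langle x_i:i\in J\rangle$ is small on each of the planes it contains. So it agrees with $\Lambda$ up to a factor, and $\Lambda$ is small on this space. Taking $|J|=3$ shows that the choice of $i_0$ does not matter.

If $I'=(I\setminus\{i_0\})\cup\{i_1\}$ is another basis, the planes
$$U_{I\setminus\{i_0,i\}}=U_{I'\setminus\{i_1,i\}}$$
used in the two constructions coincide. Any two bases are connected by such exchanges. So, up to a factor, $\Lambda$ does not depend on $I$. Every $U_S$ is spanned by part of some dual basis, and the first claim follows.

The bound $c(S)\ge0$ is (F2). If $\dim U_S\le m$, then $c(S)\le e$ by Proposition 9. Otherwise write $U_S=\langle x_i:i\in J\rangle$ for a suitable dual basis. Partition $J$ into $J_0,J_1,J_2,J_3$ with $|J_0|=3u$ and $|J_0|+|J_l|\le m$ for $l=1,2,3$.

The three spaces spanned by $J_0\cup J_l$ each have $c\le e$. Their common subspace spanned by $J_0$ has $c\ge0$. Applying (F1) twice gives $c(S)\le3e$. ∎

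## 9. Almost all products are evaluations

Put $D=D(\Lambda K)$, $D'=D(\Lambda'K)$ and $c_0=c(\varnothing)$. By Proposition 10, both divisors have degree at most $n-1+g_0+3e$.

For $U_S\ne0$, define the effective divisor
$$Z_S=D-D(\Lambda U_S).$$
It increases with $S$. Write $Z_i=Z_{\{i\}}$. If $S$ is independent and $|S|\le n-3u$, then $\deg Z_S=|S|+c_0-c(S)$. Hence
$$|S|+c_0-3e\ \le\ \deg Z_S\ \le\ |S|+c_0 .\tag{5}$$

Suppose $\deg Z_i=1$. Then $Z_i=P_i$ is a place of degree one. Let $\pi$ be a uniformizer at $P_i$, and let $D(P_i)$ denote the coefficient of $P_i$ in $D$. The linear form
$$x\longmapsto\big(\pi^{D(P_i)}\Lambda x\big)(P_i)\tag{6}$$
is nonzero and vanishes on $\ker\varphi_i$. So it is a nonzero multiple of $\varphi_i$.

**Lemma 11.** *There is a set $G_\varphi$ of at least $R-13e$ indices for which the $Z_i=P_i$ are distinct places of degree one.*

*Proof.* *Indices with $Z_i=0$.* Let $S$ be an independent set of such indices with $|S|\le n-3u$. Extend it to a basis $I$, with dual basis $(x_i)$. For a place $P$ and an integer $l\ge1$, put
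$$N_{P,l}=\{i\in I:\operatorname{ord}_P(\Lambda x_i)+D(P)<l\}.$$
For $S'\subseteq S$, we have $Z_{S'}(P)\ge l$ if and only if $N_{P,l}\subseteq S'$. Since $Z_\varnothing=0$ and $Z_i=0$ for $i\in S$, each $N_{P,l}$ contained in $S$ has at least two elements.

For a uniformly random subset $S'\subseteq S$, the expected value of $\deg Z_{S'}$ is therefore at most $\frac14\deg Z_S$. By (5),
$$\tfrac12|S|+c_0-3e\le\tfrac14(|S|+c_0).$$
So $|S|\le12e-3c_0$.

*Indices with $\deg Z_i\ge2$.* Let $S$ be an independent set of such indices with $|S|\le n-3u$. For distinct $i,j\in S$ we have $\ker\varphi_i+\ker\varphi_j=K$, so $Z_i$ and $Z_j$ have disjoint supports. Thus $2|S|\le\deg Z_S\le|S|+c_0$, and $|S|\le c_0$.

Both bounds are smaller than $n-3u$, so they hold without the restriction on $|S|$. Let $B$ be the set of indices with $\deg Z_i\ne1$. We have shown that $B$ has rank at most $12e$.

*Repetitions.* Outside $B$, keep one index for each place that occurs, and let $p$ be the number of indices discarded. By (6), indices with the same place have proportional forms.

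Adjoin to $B$ a set of $p'=\min\{p,e+1\}$ discarded indices, together with their kept representatives. The resulting set has rank at most $13e+1\le n-3u$ and nullity at least $\nu_\varphi(B)+p'$. Proposition 9(b) gives $\nu_\varphi(B)+p'\le e$. Hence $p'=p$, and
$$|B|+p\le12e+\nu_\varphi(B)+p\le13e .$$
∎

The same argument for $\psi$ gives a set $G_\psi$ and distinct places $P_i'$.

**Lemma 12.** *We have $P_i=P_i'$ for all but at most $15e$ indices in $G_\varphi\cap G_\psi$.*

*Proof.* Suppose there are more than $15e$ exceptions. Join two exceptions $i,j$ if $P_i=P'_j$ or $P_j=P'_i$. This graph has maximum degree at most two, so it has $5e+1$ pairwise nonadjacent vertices. By Proposition 9(b), these contain a set $J$ of size $y=3e+1$ that is independent for both $\varphi$ and $\psi$. The $2y$ places $P_i,P_i'$ with $i\in J$ are all distinct.

By Lemma 1(b), we can choose $S$ and then $T$ so that $S,T,J$ are disjoint, $S\cup J$ is $\varphi$-independent, $T\cup J$ is $\psi$-independent, and
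$$\dim U_{S\cup J}=\dim V_{T\cup J}=3u .$$
Then $\dim U_S=\dim V_T=3u+y\le m$. Put
$$E=\Lambda U_{S\cup J}\cdot\Lambda'V_T,\qquad E'=\Lambda U_S\cdot\Lambda'V_{T\cup J},\qquad D_*=D(\Lambda U_S)+D(\Lambda'V_T).$$
We have $\deg D_*\le6u+2y-2+2g<n$, so evaluation at $Q$ is injective on $E+E'$. The image lies in the span of the $w_i$ with $i\notin S\cup T\cup J$. Hence
$$\dim(E+E')\le6u+y-1+g .$$
By Proposition 9(a) and Lemma 8, each of $E,E'$ has dimension at least $6u+y-1+g_0$. Therefore
$$\dim(E\cap E')\ge6u+y-1+2g_0-g>g_0 .$$

For $i\in J$, the form $\varphi_i$ vanishes on $U_{S\cup J}$ but not on $U_S$. By (6), $E\subseteq L(D_*-\sum_JP_i)$. Similarly, $E'\subseteq L(D_*-\sum_JP_i')$. Thus
$$\deg(E\cap E')\le\deg D_*-2y\le6u-2+2g .$$
Now (F2) gives $y\le3g-3g_0=3e$, a contradiction. ∎

We have found at least $R-13e$ places of degree one. At least $R-26e-15e=R-41e$ indices have $P_i=P_i'$. It remains to show that these objects are defined over $\mathbb F_q$.

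## 10. Descent to $\mathbb F_q$

Let $\Phi$ act on $K=\mathbb F_{q^n}\otimes k$ as the identity on the first factor and the $q$-th power on the second. Its fixed field is $\mathbb F_{q^n}$, and it preserves every $U_S$ and $V_T$.

**Lemma 13.** *There is an automorphism $\tilde\Phi$ of $F$ that acts as the $q$-th power on $k$, preserves $\mathcal O_Q$, and satisfies $(\tilde\Phi z)(Q)=\Phi(z(Q))$ for $z\in\mathcal O_Q$.*

*Proof.* Choose a place $P$ of degree one, and put $E=L((2g+2)P)$. Its dimension is $2g+3-g_0$. Let $E(Q)$ be its image in $K$, and put $A=\Phi(E(Q))$.

Take $B=V_T$ of dimension $3u$. Since $\Phi B=B$, Riemann–Roch gives
$$\dim AB=\dim E(Q)B\le(2g+2)+\delta(B)+1-g_0=\dim A+\delta(B).$$
Thus $\gamma(A,B)\le\operatorname{ex}(B)\le g$. By Lemma 7, $A$ has a lift $\tilde A$ of degree at most $4g+2$. Rescale it so that $1\in\tilde A$.

The map $\Phi$ induces a semilinear bijection $\tilde\Phi:E\to\tilde A$ fixing $1$. It carries quadratic relations to quadratic relations. Indeed, the transformed expression lies in $L(2D(\tilde A))$ and vanishes at $Q$, so (F3) applies.

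By the theorem on equations of curves, the ring $\mathcal R=\bigcup_iL(iP)$ is generated by $E$. Its relations are generated by these quadrics and by the identification of $1\in E$ with the unit. So $\tilde\Phi$ extends to a semilinear ring homomorphism $\mathcal R\to\mathcal O_Q$ compatible with evaluation.

The quotient of $\mathcal R$ by any nonzero ideal is finite-dimensional, while $\tilde A$ contains nonconstant functions. So this homomorphism is injective and extends to $F$. Choose $z\in E$ of degree $2g+2$. Then
$$[F:\tilde\Phi F]\,(2g+2)=\deg\tilde\Phi z\le4g+2 ,$$
so $\tilde\Phi$ is surjective. The remaining claims hold because $\mathcal O_Q$ is the localization of $\mathcal R$ at the kernel of evaluation. ∎

*Proof of Theorem C.* The automorphism $\tilde\Phi$ preserves degrees of functions. By (F3), we obtain:

> (∗) If $z\in\mathcal O_Q$ has degree less than $n/2$ and $\Phi^j$ fixes $z(Q)$, then $\tilde\Phi^j$ fixes $z$.

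Every element of $K$ is fixed by some $\Phi^{\ell^i}$. Since $k$ and the space $E$ of Lemma 13 generate $F$, (∗) shows that every element of $F$ is fixed by some $\tilde\Phi^{\ell^i}$. So $\tilde\Phi$ defines a continuous semilinear action of $\operatorname{Gal}(k/\mathbb F_q)\cong\mathbb Z_\ell$ on $F$.

By Galois descent, $F=F_0\otimes_{\mathbb F_q}k$, where $F_0$ is the fixed field. Thus $F_0$ is the function field of a curve $C/\mathbb F_q$ of genus $g_0$. Invariant divisors of $F$ descend to divisors of $C$ of the same degree.

Let $(x_i)$ be dual to a $\varphi$-basis, and fix one of its indices $i_0$. The $x_i$ lie in $\mathbb F_{q^n}$. By Proposition 10 and (∗), all the ratios $\Lambda x_i/\Lambda x_{i_0}$ lie in $F_0$. Their values at $Q$ span $\mathbb F_{q^n}$, and all values of $F_0\cap\mathcal O_Q$ are fixed by $\Phi$. So the point of $C$ below $Q$ has residue field $\mathbb F_{q^n}$.

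Rescale $\Lambda$ so that $\Lambda x_{i_0}\in F_0$. This does not change the $Z_i$, and now $\Lambda(\mathbb F_{q^n})\subset F_0$. Do the same for $\Lambda'$. The divisors $D,D'$ and all the $Z_i$ are then invariant. So the distinct places $P_i$ of Lemma 11 are rational points of $C$. This proves (a).

Finally, by weak approximation, multiply $\Lambda$ and $\Lambda'$ by functions in $F_0$ with value $1$ at $Q$, chosen so that $D$ and $D'$ avoid the $P_i$. Formula (6) and Lemma 12 then give (b). ∎
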